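\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Remark}[Lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\X}{\mathfrak{X}}
\newcommand{\LL}{\mathfrak{L}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Subspaces of $c_0$ with tight structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a subspace $\X$ of $c_0$, not isomorphic to $c_0$, on which every operator is a multiple of the identity plus an operator factoring through $c_0$. The only nontrivial decomposition of $\X$ is $\X\oplus c_0$, and $\LL(\X)$ has exactly four closed ideals. More generally, the commutant of any set of operators on $c_0$ is the algebra of operators on some subspace of $c_0$, modulo those factoring through $c_0$. In particular some subspace of $c_0$ is isomorphic to its cube but not to its square, so the Schroeder--Bernstein problem has a negative solution inside $c_0$.
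\end{abstract}
\maketitle

\section*{\textbf{Introduction}}

Every infinite dimensional subspace $X$ of $c_0$ contains a complemented copy of $c_0$. Hence it carries a large ideal $\G(X)$ of operators which factor through $c_0$. We show that, apart from the multiples of the identity, there need be no other operators.

\begin{ThmA}
There exists a subspace $\X$ of $c_0$ with the following properties.
\begin{enumerate}
\item[(i)] $\LL(\X)=\R I\oplus\G(\X)$. In particular $\X$ is not isomorphic to $c_0$.
\item[(ii)] If $\X=Y\oplus Y'$ with $Y,Y'$ infinite dimensional, then one summand is isomorphic to $c_0$ and the other to $\X$.
\item[(iii)] The closed ideals of $\LL(\X)$ are $\{0\}$, the compact operators, $\G(\X)$ and $\LL(\X)$.
\item[(iv)] The dual $\X^*$ is not isomorphic to $\ell_1$, and every operator on it is a multiple of the identity plus an operator factoring through $\ell_1$.
\end{enumerate}
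\end{ThmA}

Properties (i) and (ii) were obtained for a nonseparable $C(K)$ space by Koszmider \cite{Ko} under an additional axiom, and by Koszmider and Laustsen \cite{KL} in ZFC. The closed ideals for such a space are described in \cite{KK}. Koszmider asked for separable analogues. Argyros and Raikoftsalis \cite{AR} constructed separable spaces satisfying (ii), which they called strictly quasi-prime. Their examples are not $c_0$ saturated.

Argyros and Petsoulas \cite{AP} then used the methods of hereditarily indecomposable (HI) spaces to build a $c_0$ saturated space $\X_0$. Each operator on $\X_0$ has the form $\lambda I+S$, where $S$ can be an isomorphism only on subspaces which embed into $c_0$. In each nontrivial decomposition of $\X_0$ one summand embeds into $c_0$. Thus in \cite{AP} the subspaces of $c_0$ form the class of negligible spaces. Theorem A shows that the tightest possible structure already occurs within that class.

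The scalars in (i) can be replaced by many other algebras. We write $\cS'$ for the commutant of a set $\cS$ of operators.

\begin{ThmB}
Let $V$ be a nonzero finite dimensional space or a space isomorphic to $c_0$, and let $\cS\subset\LL(V)$. There exist a subspace $\X$ of $c_0$ and a bounded unital injective homomorphism $\Phi:\cS'\to\LL(\X)$ such that
\[\LL(\X)=\Phi(\cS')\oplus\G(\X),\]
and the direct sum is topological.
\end{ThmB}

As a consequence, the phenomena discovered by Gowers \cite{Go} and by Gowers and Maurey \cite{GM} take place inside $c_0$.

\begin{ThmC}
For every integer $d\ge2$ there exists a subspace $\X$ of $c_0$ such that, for $r,s\ge1$, $\X^r$ is isomorphic to $\X^s$ if and only if $r\equiv s\pmod d$. In particular $\X$ and $\X^2$ are not isomorphic, although each is isomorphic to a complemented subspace of the other.
\end{ThmC}

The space of Theorem A is easy to describe. We take finite probability spaces $\Omega_k$ with $|\Omega_{k+1}|=|\Omega_k|^{10}$ and random Euclidean embeddings $G_k:L_2(\Omega_k)\to L_4(\Omega_{k+1})$, and we set
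\[\X=\Big\{(x_k)\in\Big(\sum_kL_\infty(\Omega_k)\Big)_{c_0}:\ G_k^*x_{k+1}=\tfrac1{64}\,x_k\text{ for all }k\Big\}.\]
Every normalized weakly null sequence in $\X$ has a subsequence equivalent to the $c_0$ basis, so HI methods are not available. Instead, an operator on $\X$ induces one on $c_0/\X$, which is a $c_0$ sum of Euclidean spaces. We first show that, after a scalar is subtracted, the blocks of the induced operator have Hilbert--Schmidt norms of at most geometric growth. The blocks of the identity grow doubly exponentially. We then show that geometric growth improves itself to the exact inequality needed for a factorization through $c_0$.

Several ingredients are classical. Random finite dimensional spaces with few operators are due to Gluskin \cite{Gl} and Szarek \cite{Sz}. Their direct sums can have nonzero homomorphisms from the algebra of operators to the scalars (Mankiewicz \cite{M}), but they always have many projections. Our scalar $\lambda$ is a limit of normalized traces, as in Enflo's work \cite{E}. Hilbertian annihilators in $L_1$ were studied by Kislyakov \cite{Ki}, and they underlie Pisier's space \cite{Pi}, on which the finite rank operators are uniformly nuclear. The device of truncating a function and then correcting the error is familiar from the theory of the disc algebra (see \cite{B}).

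Section 1 defines the space. Section 2 contains the estimate of the blocks and Section 3 the basic inequality. Theorem B is proved in Section 4, and Theorems A and C in Section 5.

We use the following conventions and standard facts.
\begin{enumerate}
\item[i.] Scalars are real, subspaces are closed and operators are bounded. Complexification gives Theorem A(i) over $\mathbb C$.
\item[ii.] For a Hilbert space valued function $F$ we denote its pointwise norm by $|F|$. We often use the inequality $\|F1_{\{|F|>s\}}\|_2\le\|F\|_4^2/s$.
\item[iii.] Tensor products are algebraic. If $M:E\to F^*$ is an operator and $K=\sum e_n\otimes f_n\in E\otimes F$, then $\ip MK=\sum\ip{Me_n}{f_n}$. A tensor in a product of two function spaces is regarded as a kernel $K(\omega,\omega')$, with columns $K(\cdot,\omega')$.
\item[iv.] An operator from a subspace of a separable space into $c_0$ extends to the whole space with at most twice the norm (Sobczyk \cite{So}). Infinite dimensional complemented subspaces of $c_0$ are isomorphic to $c_0$ (Pe\l czy\'nski \cite{Pe}). The identities of the spaces $\ell_2^n$ do not factor through $c_0$, or through $\ell_1$, with uniformly bounded norms (Grothendieck).
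\item[v.] The letter $C$ denotes constants depending only on the integer $N_0$ fixed below.
\end{enumerate}

\section{\textbf{The definition of the space $\X$}}

In this section we choose the random embeddings, define $\X$, and record the identity on which the later estimates rest.

Fix a large even integer $N_0$ and put
\[N_{k+1}=N_k^{10},\qquad t_k=(10\log N_{k+1})^{1/2}\le C4^k\qquad(k\ge0).\]
Let $\Omega_k$ be pairwise disjoint sets with $|\Omega_k|=N_k$, each with its uniform probability. Divide $\Omega_k$ into halves $\Omega_k^0,\Omega_k^1$, and set $H_k=L_2(\Omega_k)$. A kernel $u\in H_k\otimes H_l$ is also an integral operator $H_l\to H_k$. Its Hilbert--Schmidt norm is $\|u\|_2$, and if $k=l$ then $\tr u=\int u(\omega,\omega)\,d\omega$.

For $k<l$ let $\mathcal N_{kl}$ be a $\frac12$-net in the unit sphere of $H_k\otimes H_l$. Let $\mathcal N_{ll}$ be a $\frac12$-net in the unit sphere of the trace zero part of $H_l\otimes H_l$. We choose these nets with at most $5^{N_l^2}$ elements.

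\begin{Lemma}\label{random}
There exist maps $\xi_l:\Omega_{l+1}\to H_l$, whose values are functions of constant modulus $\sqrt{N_l}$, such that the operators $G_lh=\ip{\xi_l(\cdot)}h$ satisfy the following.
\begin{enumerate}
\item[(i)] $\int(G_lh)^4\le4\|h\|_2^4$. For $\epsilon=0,1$, the operator $\Sigma_l^\epsilon=2\int_{\Omega_{l+1}^\epsilon}\xi_l\otimes\xi_l$ satisfies $\|\Sigma_l^\epsilon-I\|\le N_l^{-3}$. If $\tr u=0$, then $\int|\ip{u\xi_l}{\xi_l}|\le2\|u\|_2$.
\item[(ii)] $|\ip{\xi_l(\omega)}{\xi_l(\omega')}|\le t_l\sqrt{N_l}$ whenever $\omega\ne\omega'$.
\item[(iii)] If $k\le l$ and $u\in\mathcal N_{kl}$, then all but at most $2N_l^2$ points $\omega'\in\Omega_{l+1}$ satisfy
\[|\ip v{u\xi_l(\omega')}|\le t_l\|u^*v\|_2\]
for all $v=1_\omega$ with $\omega\in\Omega_k$ and all $v=\xi_k(\omega)$ with $\omega\in\Omega_{k+1}\setminus\{\omega'\}$.
\item[(iv)] $\int(|G_lh|-2t_l)_+\le1/N_l$ whenever $\|h\|_2\le1$.
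\end{enumerate}
\end{Lemma}

\begin{proof}
Suppose that $\xi_0,\dots,\xi_{l-1}$ have been chosen, and write $n=N_l$, $N=N_{l+1}$, $t=t_l$. Take independent random vectors $\xi_l(\omega)$ whose coordinates in the orthonormal basis $(\sqrt n1_\eta)_{\eta\in\Omega_l}$ are independent signs. The failure probabilities below have sum less than one if $N_0$ is large.

We apply Hoeffding's inequality to the monomials of degree at most four in the coordinates. Outside an event of probability $4(n+1)^4e^{-n^2/4}$, the mean of each of them over either half of $\Omega_{l+1}$ is within $n^{-4}$ of its expectation. The entries of $\Sigma_l^\epsilon-I$ are then at most $n^{-4}$ in modulus. The coefficients of $h$ and $u$ have $\ell_1$ norms at most $\sqrt n\|h\|_2$ and $n\|u\|_2$. Hence $\int(G_lh)^4\le(3+n^{-2})\|h\|_2^4$, and $\int\ip{u\xi_l}{\xi_l}^2\le(2+n^{-2})\|u\|_2^2$ if $\tr u=0$. This gives (i).

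For a fixed $h$ we have $|\ip{\xi_l(\omega')}h|>t\|h\|_2$ with probability at most $2e^{-t^2/2}=2N^{-5}$. Thus (ii) fails with probability at most $2N^{-3}$.

For (iii), fix $k$ and $u$, and order $\Omega_{l+1}$. Call $\omega'$ bad if the inequality fails for one of the listed vectors $v$, leaving out the vectors $\xi_l(\omega)$ with $\omega>\omega'$. Conditionally on the preceding vectors, $\omega'$ is bad with probability at most $4N^{-4}$. So the probability that at least $n^2$ points are bad is at most $(4N^{-3})^{n^2}$. The same is true for the reversed order. A union bound over the two orders and the at most $(l+1)5^{n^2}$ choices of $(k,u)$ gives (iii).

The same count shows that, with probability close to one, $|G_lh|>t$ at fewer than $n^2$ points for each $h$ in a $\frac12$-net of the sphere of $H_l$. For these $h$ we get $\int(|G_lh|-t)_+\le n^{5/2}/N\le1/(2n)$. This inequality passes to the convex hull of the net, which contains the ball of radius $\frac12$. This gives (iv).
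\end{proof}

Let $H$ be a Hilbert space, $u\in H_k\otimes H$ and $y=(G_k\otimes1)u$. By (i) and Minkowski's inequality we have the first estimate below. The second follows from the first, H\"older's inequality and $\int_{\Omega_{k+1}^0}|y|^2\ge\frac14\|u\|_2^2$.
\begin{equation}\label{khin}
\|y\|_4^2\le2\|u\|_2^2,\qquad\|u\|_2\le16\int_{\Omega_{k+1}^0}|y|.
\end{equation}
This provides two ways of lifting through $G_k^*$. By duality,
\begin{equation}\label{lift}
\text{every }h\in H_k\text{ equals }G_k^*\psi\text{ for some }\psi\text{ supported in }\Omega_{k+1}^0\text{ with }\|\psi\|_\infty\le16\|h\|_2.
\end{equation}
Also the linear map $U_k=2\cdot1_{\Omega_{k+1}^0}G_k(\Sigma_k^0)^{-1}$ satisfies
\begin{equation}\label{U}
G_k^*U_k=I,\qquad\|U_kh\|_4\le3\|h\|_2.
\end{equation}

We turn to the data of Theorem B. We may assume that $V=c_0(J)$, with $J$ finite or countably infinite. An operator on $V$ is a matrix $(\rho_{ij})$ with $\sup_i\sum_j|\rho_{ij}|<\infty$ and columns in $c_0(J)$. The unit ball of $\LL(V)$ is separable and metrizable in the strong operator topology. So, without changing $\cS'$, we may assume that $\cS$ is a nonempty countable subset of that ball.

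Let $(\rho_k)_{k\ge0}$ be a sequence in $\cS$ in which each element occurs infinitely often. Put $\rho_k^0=I$ and $\rho_k^1=\rho_k$, and let $\rho_k(\omega)=\rho_k^\epsilon$ for $\omega\in\Omega_{k+1}^\epsilon$. For Theorem A, the set $J$ is a singleton and every $\rho_k$ equals $1$.

A \emph{cell} is a pair $c=(k,i)$ with $k\ge0$ and $i\in J$, and $k$ is its \emph{level}. Put $\Omega_c=\Omega_k\times\{i\}$ and $H_c=L_2(\Omega_c)$, identified with $H_k$. Let $\Omega$ be the union of the sets $\Omega_c$, with the sum of their measures. We set
\[Z=c_0(\Omega),\qquad L=Z^*=L_1(\Omega),\qquad W=\Big(\sum_cH_c\Big)_{c_0},\qquad W^*=\Big(\sum_cH_c\Big)_{\ell_1}.\]
Thus $Z$ is isometric to $c_0$ and $L$ to $\ell_1$. An element $x$ of $Z$ or $W$ is a sequence of functions $x_k:\Omega_k\to V$.

\begin{Definition}
Let $\theta=1/64$ and define $q:Z\to W$ by
\[(qx)_k=\int_{\Omega_{k+1}}\xi_k(\omega)\otimes\rho_k(\omega)x_{k+1}(\omega)\,d\omega-\theta x_k.\]
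The space $\X$ is the kernel of $q$. We put $D=q^*$ and $R=D(W^*)\subset L$.
\end{Definition}

For $c=(k,i)$ and a function $f$ on $\Omega_{k+1}$, let $\Gamma_cf$ be the function on the cells of level $k+1$ given by $(\Gamma_cf)(\omega,j)=\rho_k(\omega)_{ij}f(\omega)$. Then $\sum_j|\Gamma_cf(\omega,j)|\le|f(\omega)|$ and
\[Dh=\Gamma_cG_kh-\theta h\qquad(h\in H_c).\]
If $\psi\in Z$ is supported in $\Omega_{l+1}^0\times\{j\}$, then $q\psi$ has just two components:
\begin{equation}\label{qpsi}
G_l^*\psi\text{ in the cell }(l,j),\qquad-\theta\psi\text{ in the cell }(l+1,j).
\end{equation}

\begin{Lemma}\label{lower}
Let $H$ be a Hilbert space, $u=(u_c)\in W^*\otimes H$ and $F=(D\otimes1)u$. Then
\[\|u_{(k,i)}\|_2\le16\sum_{n\ge0}4^{-n}\int_{\Omega_{(k+1+n,i)}}|F|.\]
Consequently $D$ is an isomorphic embedding, $q$ is onto and $R=\X^\perp$.
\end{Lemma}

\begin{proof}
On $\Omega_{k+1}^0\times\{i\}$ we have $F=(G_k\otimes1)u_{(k,i)}-\theta u_{(k+1,i)}$. By \eqref{khin},
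\[\|u_{(k,i)}\|_2\le16\int_{\Omega_{(k+1,i)}}|F|+\tfrac14\|u_{(k+1,i)}\|_2.\]
Iterate this inequality. The last assertions follow by taking $H=\R$.
\end{proof}

\begin{Definition}
An \emph{admissible pair} $(M,A)$ consists of $M\in\LL(L)$ and $A\in\LL(W^*)$ with $MD=DA$. For $c=(k,i)$ and $d=(l,j)$, the \emph{block} $a_{kl}^{ij}\in H_k\otimes H_l$ is defined by $\ip{a_{kl}^{ij}}{h\otimes w}=\ip{Ah}w$ for $h\in H_c$ and $w\in H_d$.
\end{Definition}

By Lemma \ref{lower}, $\|A\|\le C\|M\|$. For $\phi\in W^*\otimes Z$ and $K\in L\otimes Z$ we have
\begin{equation}\label{identity}
\ip A{(1\otimes q)\phi}=\ip M{(D\otimes1)\phi},\qquad
|\ip MK|\le\|M\|\int_\Omega\sup_{\omega'}|K(\omega,\omega')|\,d\omega.
\end{equation}
The inequality holds because $\ip MK=\int\ip{M\delta_\omega}{K(\omega,\cdot)}\,d\omega$, where $\delta_\omega$ is the $L$-normalized indicator of $\omega$.

Let $\Lambda$ be a matrix with $\sup_i\sum_j|\Lambda_{ij}|<\infty$ which commutes with $\cS$. Send a function $f$ on the cell $(k,i)$ to the function equal to $\Lambda_{ij}f$ on each cell $(k,j)$. This defines an admissible pair with blocks $\delta_{kl}\Lambda_{ij}I$. If $\Lambda\in\cS'$, these two operators are the adjoints of the pointwise actions $\Lambda_Z$ and $\Lambda_W$ of $\Lambda$ on $Z$ and $W$, and $q\Lambda_Z=\Lambda_Wq$. We define $\Phi(\Lambda)=\Lambda_Z|_\X$.

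\section{\textbf{Estimating the blocks of an operator}}

The aim of this section is the following proposition.

\begin{Proposition}\label{blocks}
Let $(M,A)$ be admissible with $\|M\|\le1$. There exists a matrix $\Lambda$ commuting with $\cS$ such that $\sup_i\sum_j|\Lambda_{ij}|\le C$ and
\[\|a_{kl}^{ij}-\delta_{kl}\Lambda_{ij}I\|_2\le C4^{\max(k,l)}\qquad\text{for all }i,j,k,l.\]
If $A$ is an adjoint operator, then $\Lambda\in\cS'$.
\end{Proposition}

Fix such a pair. Put $\lambda_k^{ij}=N_k^{-1}\tr a_{kk}^{ij}$ and $\Lambda_k=(\lambda_k^{ij})_{i,j}$. Computing the traces in an orthonormal basis gives $\sum_j|\lambda_k^{ij}|\le\|A\|\le C$.

\begin{Lemma}\label{crude}
$\|a_{kl}^{ij}-\delta_{kl}\lambda_k^{ij}I\|_2\le C4^{\max(k,l)}$.
\end{Lemma}

\begin{proof}
Fix $i,j,k$, omit the indices $i,j$, and denote the left side by $\alpha_l$. The blocks have operator norm at most $C$, so $\|a_{kl}\|_2$ and $\alpha_l$ are at most $C\sqrt{N_k}$ for all $l$. Let $\phi\in H_k\otimes H_{l+1}$ be supported in $\Omega_k\times\Omega_{l+1}^0$. Place its variables in the cells $(k,i)$ and $(l+1,j)$. By \eqref{qpsi} and \eqref{identity},
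\begin{equation}\label{test}
\big|\ip{a_{kl}}{(1\otimes G_l^*)\phi}-\theta\ip{a_{k,l+1}}\phi\big|
\le\int_{\Omega_{k+1}}\max_{\omega'}|(G_k\otimes1)\phi|+\theta\int_{\Omega_k}\max_{\omega'}|\phi|.
\end{equation}

\noindent\textbf{Case 1.} Let $l\ge k$ and $u\in\mathcal N_{kl}$. Put $\phi(\cdot,\omega')=2u\xi_l(\omega')$ at those $\omega'\in\Omega_{l+1}^0$ which satisfy Lemma \ref{random}(iii). Let the other columns be zero. Then $\|\phi\|_2\le3$ and $(1\otimes G_l^*)\phi=u\Sigma$, where
\[\|\Sigma-I\|\le N_l^{-3}+4N_l^3/N_{l+1}\le N_l^{-1}.\]
Hence $|\ip{a_{kl}}{u\Sigma-u}|\le C$.

The choice of the columns gives $|\phi(\omega,\omega')|\le2t_l\|u(\omega,\cdot)\|_2$ for $\omega\in\Omega_k$. For $\omega\in\Omega_{k+1}\setminus\{\omega'\}$ it gives
\[|(G_k\otimes1)\phi(\omega,\omega')|\le2t_l\|u^*\xi_k(\omega)\|_2.\]
The entries with $\omega=\omega'$ occur only if $k=l$. They are bounded by $2|\ip{u\xi_k(\omega)}{\xi_k(\omega)}|$, whose integral is at most $4$ because $\tr u=0$. So the right side of \eqref{test} is at most $Ct_l$, and
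\[|\ip{a_{kl}}u|\le C4^l+3\theta\alpha_{l+1}.\]
Taking the maximum over the net we get $\alpha_l\le C4^l+\frac18\alpha_{l+1}$. The sequence $(\alpha_l)$ is bounded, so iteration yields $\alpha_l\le C4^l$.

\noindent\textbf{Case 2.} Let $l<k$ and $u\in H_k\otimes H_l$ with $\|u\|_2=1$. Lift each row of $u$ by \eqref{lift}. This gives $\phi$ with $(1\otimes G_l^*)\phi=u$ and $|\phi(\omega,\omega')|\le16\|u(\omega,\cdot)\|_2$. There are $N_{l+1}\le N_k$ columns, each of norm at most $16$ in $H_k$. By Lemma \ref{random}(iv), the first integral in \eqref{test} is at most $16(2t_k+1)$. The second is at most $16$.

Also $\|\phi\|_2\le16$, and $|\tr\phi|\le16$ if $l+1=k$. Thus $|\ip{a_{k,l+1}}\phi|\le16\alpha_{l+1}+C$, and \eqref{test} gives $\alpha_l\le C4^k+\frac14\alpha_{l+1}$. Since $\alpha_k\le C4^k$ by Case 1, downward induction completes the proof.
\end{proof}

\begin{Lemma}\label{traces}
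Let $\eta_k=4^kN_k^{-1/2}$. For $\epsilon=0,1$, every entry of $\rho_k^\epsilon\Lambda_{k+1}-\Lambda_k\rho_k^\epsilon$ has modulus at most $C\eta_k$.
\end{Lemma}

\begin{proof}
We compare both products with the diagonal of $M$. Write $N=N_{k+1}$. For $\omega\in\Omega_{k+1}$ let $\mu^{ij}(\omega)$ be the value of $M1_{(\omega,i)}$ at $(\omega,j)$. The constants in the $O$-terms below depend only on $N_0$.

First let $|f|\le1$ on $\Omega_{k+1}$, and put $\phi=\sum_\omega f(\omega)1_{(\omega,i)}\otimes1_{(\omega,j)}$. Then $\ip M\phi=\int f\mu^{ij}$. The entries of $(G_{k+1}\otimes1)\phi$ have modulus at most $N^{-1/2}$. Hence
\[\ip M{(D\otimes1)\phi}=-\theta\int f\mu^{ij}+O(N^{-1/2}).\]
On the other hand $\|q1_{(\omega,j)}+\theta1_{(\omega,j)}\|_W\le\sqrt{N_k}/N$ and $\|1_{(\omega,i)}\|_2=N^{-1/2}$. Moreover $\tr\phi=\int f$ and $\|\phi\|_2\le N^{-1/2}$. By Lemma \ref{crude},
\[\ip A{(1\otimes q)\phi}=-\theta\lambda_{k+1}^{ij}\int f+O\big(4^kN^{-1/2}+(N_k/N)^{1/2}\big).\]
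These two quantities are equal by \eqref{identity}, and $f$ is arbitrary. Therefore
\begin{equation}\label{diag}
\int_{\Omega_{k+1}}|\mu^{ij}-\lambda_{k+1}^{ij}|\le C\eta_k.
\end{equation}

Next let $\phi\in H_{(k,i)}\otimes H_{(k+1,j)}$ have the columns $2N_k^{-1}\xi_k(\omega')$ for $\omega'\in\Omega_{k+1}^\epsilon$, and zero columns elsewhere. Then $|\phi|\le2N_k^{-1/2}$. The kernel $(G_k\otimes1)\phi$ equals $2$ on the diagonal of $\Omega_{k+1}^\epsilon$. By Lemma \ref{random}(ii), its other entries are $O(\eta_k)$. Using \eqref{diag} we obtain
\[\ip M{(D\otimes1)\phi}=\sum_{i'}(\rho_k^\epsilon)_{ii'}\,2\int_{\Omega_{k+1}^\epsilon}\mu^{i'j}+O(\eta_k)
=(\rho_k^\epsilon\Lambda_{k+1})_{ij}+O(\eta_k).\]
By the definition of $q$,
\[\ip A{(1\otimes q)\phi}=\sum_{j'}\ip{a_{kk}^{ij'}}{N_k^{-1}\Sigma_k^\epsilon}(\rho_k^\epsilon)_{j'j}-\theta\ip{a_{k,k+1}^{ij}}\phi.\]
The last term is $O(\eta_k)$ by Lemma \ref{crude}. The nuclear norm of $N_k^{-1}(\Sigma_k^\epsilon-I)$ is at most $N_k^{-3}$, so the sum equals $(\Lambda_k\rho_k^\epsilon)_{ij}+O(N_k^{-3})$. Now apply \eqref{identity}.
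\end{proof}

\begin{proof}[Proof of Proposition \ref{blocks}]
By Lemma \ref{traces} with $\epsilon=0$, the matrices $\Lambda_k$ converge to a matrix $\Lambda$, with $|\lambda_k^{ij}-\Lambda_{ij}|\le C\eta_k$. Since $\|I_{H_k}\|_2=\sqrt{N_k}$, the required estimate follows from Lemma \ref{crude}. The bound for the row sums passes to the limit.

Let $\rho\in\cS$, and use Lemma \ref{traces} with $\epsilon=1$ along those $k$ for which $\rho_k=\rho$. The rows of $\rho$ belong to $\ell_1(J)$, so $\rho\Lambda_{k+1}\to\rho\Lambda$ entrywise. The rows of $\Lambda_k$ converge weak$^*$ in $\ell_1(J)$ and the columns of $\rho$ belong to $c_0(J)$, so $\Lambda_k\rho\to\Lambda\rho$ entrywise. Hence $\rho\Lambda=\Lambda\rho$.

If $A$ is an adjoint, the columns of each $\Lambda_k$ belong to $c_0(J)$. By uniform convergence, so do those of $\Lambda$.
\end{proof}

\section{\textbf{The basic inequality}}

In this section we turn geometric growth of the blocks into an exact estimate. We use only \eqref{khin}, \eqref{U} and the results derived from them in Section 1.

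\begin{Proposition}[Basic inequality]\label{basic}
Let $(M,A)$ be admissible, and suppose that $\sup4^{-k-l}\|a_{kl}^{ij}\|_2<\infty$. If $u\in W^*\otimes W$ is supported on finitely many cells in each variable, then
\[|\ip Au|\le C\|M\|\int_\Omega\|((D\otimes1)u)(\omega)\|_W\,d\omega.\]
\end{Proposition}

We need some notation. Let $L^\sharp$ be the space of those $f\in L$ for which the norm $\sum_{(k,i)}4^k\int_{\Omega_{(k,i)}}|f|$ is finite. We identify functions on the set of cells with functions on $\Omega$ which are constant on each $\Omega_c$.

For $c=(k,i)$ and $c'=(k+1,j)$ put $p(c,c')=\delta_{ij}+|(\rho_k)_{ij}|$. Put $p(c,c')=0$ for all other pairs. Then $|\Gamma_cf|\le p(c,c')|f|$ on $\Omega_{c'}$, and $\sum_{c'}p(c,c')\le2$. For a function $m$ on the cells define
\[(Pm)(c')=\sum_cm(c)p(c,c'),\qquad Q=\sum_{n\ge0}16^{-n}P^n.\]
The positive operator $P$ has norm at most $8$ for the norms of both $L$ and $L^\sharp$. So $Q$ is bounded for both. Also $I\le Q$ and $P\le QP\le16Q$.

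The first lemma says that, modulo $R$, a square integrable function is bounded.

\begin{Lemma}\label{correct}
For every $f\in H_c$ there exists $g\in L$ with $f-g\in R$ and $|g|\le C\|f\|_2\,Q1_c$.
\end{Lemma}

\begin{proof}
Let $c=(k,i)$ and $y=\theta^{-1}G_kf$. Then $f+\theta^{-1}Df=\Gamma_cy$. By \eqref{khin} we can truncate $y$ and write $y=y'+y''$, with $\|y'\|_\infty\le C\|f\|_2$ and $\|y''\|_2\le\|f\|_2/16$. Thus $|\Gamma_cy'|\le C\|f\|_2P1_c$. The restriction of $\Gamma_cy''$ to a cell $c'$ has $L_2$ norm at most $p(c,c')\|f\|_2/16$.

Repeat the procedure with each of these restrictions. After $n$ steps $f$ is congruent modulo $R$ to $g_1+\dots+g_n+f_n$, where
\[|g_r|\le C\|f\|_2\,16^{1-r}P^r1_c,\qquad\|f_n\|_L\le8^{-n}\|f\|_2.\]
Since $R$ is closed, $g=\sum_rg_r$ has the required properties.
\end{proof}

The next lemma replaces a linear lifting by a bounded kernel whose columns remain in $R$. It is essential that both of its estimates are pointwise in $\omega$.

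\begin{Lemma}\label{approx}
Let $u\in W^*\otimes H_l$ and $F=(D\otimes1)u$. Put $m(c)=\|u_c\|_2$ and $e=|F|+Qm$. For every $\tau\ge1$ there exists a kernel $K$ on $\Omega\times\Omega_{l+1}$, supported in $\Omega\times\Omega_{l+1}^0$ and with all columns in $R$, such that
\[\|K(\omega,\cdot)\|_\infty\le C\tau^3e(\omega),\qquad\|K(\omega,\cdot)-U_lF(\omega)\|_2\le C\tau^{-1}e(\omega)\qquad(\omega\in\Omega).\]
\end{Lemma}

\begin{proof}
Write $U=U_l$ and $\bar m=m+Pm$.

\noindent\textbf{Step 1.} We split $F$ into local pieces. For $c=(k,i)$ let
\[y_c=(G_k\otimes1)u_c,\qquad y_c'=y_c1_{\{|y_c|\le\tau m(c)\}}.\]
By \eqref{khin}, $\|y_c-y_c'\|_2\le2m(c)/\tau$. Let $v_c$ be the restriction of $F-\sum_{c'}\Gamma_{c'}y'_{c'}$ to $\Omega_c$. Since $F=\sum_c(\Gamma_cy_c-\theta u_c)$, we have
\[F=\sum_c(v_c+\Gamma_cy_c'),\qquad\|v_c+\theta u_c\|_2\le2\tau^{-1}Pm(c).\]
In particular $\|v_c\|_2\le2\bar m(c)$. On $\Omega_c$ we have $|v_c|\le|F|+\tau Pm$. Put $w_c=|v_c|+\tau m(c)P1_c$. Then $|v_c|+|\Gamma_cy_c'|\le w_c$ and
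\begin{equation}\label{sums}
\sum_cw_c\le|F|+2\tau Pm\le C\tau e,\qquad\sum_c\bar m(c)\,Q1_c=Q\bar m\le17e.
\end{equation}

\noindent\textbf{Step 2.} We lift the pieces and truncate. For $h\in H_l$ put
\[U^\flat h=(Uh)1_{\{|Uh|\le\tau^2\|h\|_2\}}.\]
By \eqref{U}, $\|U^\flat h-Uh\|_2\le9\tau^{-2}\|h\|_2$. Applying $U^\flat$ to the values of $v_c$ and $y_c'$, we obtain the kernel
\[\kappa_c=U^\flat v_c+\Gamma_cU^\flat y_c'.\]
It satisfies $|\kappa_c(\omega,\omega')|\le\tau^2w_c(\omega)$. Moreover $\kappa_c=(D\otimes U)u_c+f_c+\Gamma_cf_c'$, where
\[f_c=(U^\flat-U)v_c+U(v_c+\theta u_c),\qquad f_c'=(U^\flat-U)y_c'+U(y_c'-y_c).\]
Both of these kernels have $L_2$ norm at most $C\tau^{-1}\bar m(c)$. So the function
\[s_c(\omega')=\|f_c(\cdot,\omega')\|_2+\|f_c'(\cdot,\omega')\|_2\]
satisfies $\|s_c\|_2\le C\tau^{-1}\bar m(c)$. It vanishes outside $\Omega_{l+1}^0$.

\noindent\textbf{Step 3.} We correct the columns. Apply Lemma \ref{correct} to $f_c(\cdot,\omega')$ and to the restrictions of $\Gamma_cf_c'(\cdot,\omega')$ to the cells. Since $QP\le16Q$, we get a kernel $g_c$ with
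\[\kappa_c(\cdot,\omega')-g_c(\cdot,\omega')\in R,\qquad|g_c(\omega,\omega')|\le Cs_c(\omega')\,Q1_c(\omega).\]
The set $B_c=\{s_c>\tau^3\bar m(c)\}$ has measure at most $C\tau^{-8}$. By \eqref{U} and H\"older's inequality,
\[\|(1-1_{B_c})U^\flat h-Uh\|_2\le C\tau^{-2}\|h\|_2\qquad(h\in H_l).\]
Let $K_c$ be obtained from $\kappa_c-g_c$ by replacing the columns indexed by $B_c$ with zero. Its columns belong to $R$. For every $\omega$,
\begin{align*}
\|K_c(\omega,\cdot)\|_\infty&\le\tau^2w_c(\omega)+C\tau^3\bar m(c)\,Q1_c(\omega),\\
\|K_c(\omega,\cdot)-U(v_c+\Gamma_cy_c')(\omega)\|_2&\le C\tau^{-2}w_c(\omega)+C\tau^{-1}\bar m(c)\,Q1_c(\omega).
\end{align*}
By \eqref{sums}, each column of the series $K=\sum_cK_c$ converges in $L$, and $K$ has the required properties.
\end{proof}

\begin{proof}[Proof of Proposition \ref{basic}]
Assume $\|M\|\le1$. For $E\in L$ put
\[(Q_0E)(k,i)=16\sum_{n\ge0}4^{-n}\int_{\Omega_{(k+1+n,i)}}E,\qquad Q_1E=E+QQ_0E.\]
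These positive operators are bounded on both $L$ and $L^\sharp$. By Lemma \ref{lower}, the functions in Lemma \ref{approx} satisfy $m\le e\le Q_1|F|$.

Consider any finite sum $u=\sum_du_d$ with $u_d\in W^*\otimes H_d$, and put $F_d=(D\otimes1)u_d$. We say that $E\in L$ \emph{dominates} $u$ if $|F_d|\le E$ for every cell $d$. Suppose that this is the case.

For $d=(l,j)$ let $K_d$ be given by Lemma \ref{approx} for $u_d$, with its second variable placed in the cell $(l+1,j)$. We have $\sum_dK_d=(D\otimes1)\phi$ for some $\phi\in W^*\otimes Z$. Put $u'=u-(1\otimes q)\phi$. The kernels $K_d$ have disjoint sets of nonzero columns, so \eqref{identity} gives
\begin{equation}\label{step}
|\ip Au-\ip A{u'}|\le C\tau^3\|Q_1E\|_L.
\end{equation}
By \eqref{U} and \eqref{qpsi}, the components of $(D\otimes1)u'$ are
\[F'_{(l,j)}(\omega)=G_l^*\big(U_lF_{(l,j)}(\omega)-K_{(l,j)}(\omega,\cdot)\big)+\theta K_{(l-1,j)}(\omega,\cdot),\]
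where the last term is absent for $l=0$. By Lemma \ref{approx} and \eqref{U}, the tensor $u'$ is dominated by
\[SE=3\theta E+C\tau^{-1}Q_1E.\]
Since $3\theta<\frac18$, we can fix $\tau$, depending only on $N_0$, so that $S$ has norm at most $\frac18$ on both $L$ and $L^\sharp$.

Now let $u$ be as in the statement. It is dominated by $E(\omega)=\|((D\otimes1)u)(\omega)\|_W$. This function is supported on finitely many levels, so it belongs to $L^\sharp$. Iterating the construction, we get tensors $u^{(n)}$ dominated by $S^nE$. By \eqref{step},
\[|\ip Au-\ip A{u^{(n)}}|\le C\sum_{r<n}\|S^rE\|_L\le C\|E\|_L.\]

It remains to show that $\ip A{u^{(n)}}\to0$. Each step raises the level of the second variable by at most one and preserves its index $j$. So there are $l_0$ and a finite set $J_0$ such that $u^{(n)}_{(l,j)}=0$ unless $l\le l_0+n$ and $j\in J_0$. The component of $u_d^{(n)}$ in a cell $c$ has $L_2$ norm at most $(Q_0S^nE)(c)$. With $\gamma=\sup4^{-k-l}\|a_{kl}^{ij}\|_2$ we obtain
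\[|\ip A{u^{(n)}}|\le\gamma|J_0|\sum_{l\le l_0+n}4^l\,\|Q_0S^nE\|_{L^\sharp}\le C\gamma|J_0|\,4^{l_0+n}8^{-n}\|E\|_{L^\sharp},\]
and this tends to zero.
\end{proof}

\begin{Corollary}\label{form}
Under the assumptions of Proposition \ref{basic}, there exists a bounded bilinear form $\beta$ on $L\times W$ such that $\beta(Dh,w)=\ip{Ah}w$ for all $h\in W^*$ and $w\in W$.
\end{Corollary}

\begin{proof}
The functional $(D\otimes1)u\mapsto\ip Au$, defined for finitely supported $u$, is bounded for the norm of $L_1(\Omega;W)$. Extend it by the Hahn--Banach theorem, and let $\beta(f,w)$ be its value at $f\otimes w$. The required identity follows by density.
\end{proof}

\section{\textbf{The space $\LL(\X)$}}

In this section we prove Theorem B. Corollary \ref{form} produces liftings with values in $Z^{**}=\ell_\infty(\Omega)$. A gliding hump argument brings them back to $Z$.

\begin{Lemma}\label{hump}
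Let $S\in\LL(W)$, and suppose that $S=q^{**}B$ for some operator $B:W\to Z^{**}$. Then $S=qB'$ for some operator $B':W\to Z$.
\end{Lemma}

\begin{proof}
Enumerate the cells, and let $\pi_r$ be the projection of $W$ onto the first $r$ of them. We use two observations.

First, if $\Delta\subset\Omega$ is finite, then $1_\Delta B$ has finite rank, and so $\|1_\Delta B(I-\pi_r)\|\to0$.

Second, $q(1_\Delta Bw)\to Sw$ weakly as $\Delta$ increases to $\Omega$. By Mazur's theorem, on any given finite dimensional subspace $S$ is a norm limit of operators $q\chi B$, where $\chi:\Omega\to[0,1]$ is finitely supported.

Start with $r_0=0$ and $\Delta_0=\emptyset$. At step $n$ choose $r_n>r_{n-1}$ with $\|1_{\Delta_{n-1}}B(I-\pi_{r_n})\|\le2^{-n}$, and put $p_n=\pi_{r_n}-\pi_{r_{n-1}}$. Then choose $\chi_n$ as above so that $(S-q\chi_nB)p_n$ has nuclear norm at most $2^{-n}$. Put $\Delta_n=\Delta_{n-1}\cup\operatorname{supp}\chi_n$.

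For $n\ge2$, the operator $\chi_nBp_n$ is within $2^{1-n}$ of an operator of norm at most $\|B\|$ whose values are supported in $\Delta_n\setminus\Delta_{n-2}$. Each point belongs to at most two of these sets, and $\|p_nw\|\to0$ for $w\in W$. Hence $B_1=\sum_n\chi_nBp_n$ converges strongly to an operator from $W$ to $Z$. Finally $S-qB_1$ is nuclear, so it lifts through the surjection $q$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Clearly $\Phi$ is a bounded unital homomorphism. Let $T\in\LL(\X)$. By Sobczyk's theorem it extends to $\widetilde T\in\LL(Z)$ with $\|\widetilde T\|\le2\|T\|$. Since $q$ is onto and $\widetilde T$ preserves its kernel, there is $\widehat T\in\LL(W)$ with $q\widetilde T=\widehat Tq$. The pair $(\widetilde T^*,\widehat T^*)$ is admissible.

Proposition \ref{blocks} gives $\Lambda\in\cS'$, with $\|\Lambda\|\le C\|T\|$, such that Corollary \ref{form} applies to the adjoints of $\widetilde T-\Lambda_Z$ and $\widehat T-\Lambda_W$. The resulting bilinear form defines $B:W\to L^*=Z^{**}$ with $q^{**}B=\widehat T-\Lambda_W$. By Lemma \ref{hump}, $\widehat T-\Lambda_W=qB'$ for some $B':W\to Z$. Then
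\[q(\widetilde T-\Lambda_Z-B'q)=0.\]
So $\widetilde T-\Lambda_Z-B'q$ maps $Z$ into $\X$. It agrees with $T-\Phi(\Lambda)$ on $\X$, and therefore $T-\Phi(\Lambda)\in\G(\X)$.

Suppose now that $\Lambda\in\cS'$ and $\Phi(\Lambda)\in\G(\X)$. By Sobczyk's theorem, $\Phi(\Lambda)$ extends to an operator $S:Z\to\X$. The operator $\Lambda_Z-S$ vanishes on $\X$, so it equals $Bq$ for some $B:W\to Z$. Then $qBq=q\Lambda_Z=\Lambda_Wq$, and hence $\Lambda_W=qB$. For fixed $i,j$, the operators $\Lambda_{ij}I_{H_k}$ thus factor through $c_0$ with norms bounded independently of $k$. This forces $\Lambda_{ij}=0$.

Consequently $\Phi$ is injective and the sum is direct. The map $T\mapsto\Lambda$ is bounded, so the sum is topological.
\end{proof}

Since $\G(\X)$ is an ideal, $T\mapsto\Lambda$ is a bounded unital homomorphism of $\LL(\X)$ onto $\cS'$.

\begin{Corollary}
Let $\mathcal B$ be a finite dimensional unital algebra, or the algebra $\ell_1(\Sigma)$ of a countable cancellative monoid $\Sigma$. Then $\LL(\X)/\G(\X)\cong\mathcal B$ for some subspace $\X$ of $c_0$. Moreover there is a single subspace $\X$ of $c_0$ such that every separable unital Banach algebra is a quotient of $\LL(\X)$.
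\end{Corollary}

\begin{proof}
Let $V$ be the predual of $\mathcal B$, taken to be $c_0(\Sigma)$ in the second case. All left and right multiplications on $\mathcal B$ are weak$^*$ continuous. Let $\cS$ consist of the preadjoints of the left multiplications. Then $\cS'$ consists of the preadjoints of the right multiplications, and it is isomorphic to $\mathcal B$.

For the last assertion take the free monoid on countably many generators. Sending the generators to a dense sequence in the unit ball maps $\ell_1(\Sigma)$ onto any given separable unital Banach algebra.
\end{proof}

\section{\textbf{Properties of $\X$}}

We now derive Theorems A and C.

\begin{proof}[Proof of Theorem A]
Let $J$ be a singleton and $\cS=\{1\}$. Part (i) is Theorem B. Denote by $\lambda$ the resulting homomorphism of $\LL(\X)$ onto $\R$.

(ii) One of the two projections belongs to the kernel of $\lambda$, say the one onto $Y$. Then $Y$ is isomorphic to a complemented subspace of $c_0$, so $Y\cong c_0$. The space $Y'$ contains a complemented copy of $c_0$. Hence $Y'\cong Y'\oplus c_0\cong\X$.

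(iii) Let $T\in\LL(\X)$ be compact. Then $\lambda(T)=0$. Otherwise $\G(\X)$ would contain a Fredholm operator, and hence the identity. So $T=S|_\X$ for some $S:c_0\to\X$.

Let $P_n$ be the basis projections of $c_0$ and put $T_n=SP_n|_\X$. Then $T_n^*x^*\to T^*x^*$ in norm for each $x^*\in\X^*$. By a result of Kalton \cite{Ka}, if $T_n$ and $T$ are compact and $x^{**}(T_n^*x^*)\to x^{**}(T^*x^*)$ for all $x^*$ and $x^{**}$, then $T_n\to T$ weakly. By Mazur's theorem, $T$ is a norm limit of finite rank operators. Hence every nonzero closed ideal contains all compact operators.

Suppose that an ideal contains a noncompact operator $T$. Since $\X^*$ is separable, there is a normalized weakly null sequence $(x_n)$ with $\inf\|Tx_n\|>0$. After passing to a subsequence, both $(x_n)$ and $(Tx_n)$ are equivalent to the $c_0$ basis. By Sobczyk's theorem the identity of $c_0$ factors through $T$. So the ideal contains $\G(\X)$, which has codimension one. The four ideals are distinct, because $\X$ contains a complemented copy of $c_0$.

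(iv) We have $\X^*=L/R$. By the lifting property of $\ell_1$, an operator $T$ on $L/R$ is induced by some $M\in\LL(L)$ with $M(R)\subset R$. The pair $(M,A)$ with $A=D^{-1}MD$ is admissible. Proposition \ref{blocks} and Corollary \ref{form} give $\lambda\in\R$ and $B:L\to W^*$ with $BD=A-\lambda I$.

The operator $M-\lambda I-DB$ vanishes on $R$, so it induces an operator $L/R\to L$. Its composition with the quotient map is $T-\lambda I$. Thus $T-\lambda I$ factors through $\ell_1$.

If the identity of $\X^*$ factored through $\ell_1$, then the quotient map $L\to L/R$ would have a right inverse. The space $R\cong(\sum H_k)_{\ell_1}$ would be complemented in $\ell_1$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem C]
Consider symbols $s_0,\dots,s_d,s_0^*,\dots,s_d^*$ subject to the relations $s_a^*s_b=\delta_{ab}1$. The elements
\[s_{a_1}\cdots s_{a_m}s_{b_1}^*\cdots s_{b_n}^*\qquad(m,n\ge0)\]
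form a monoid together with $0$. Let $\mathcal B$ be the Banach algebra which has these elements as its $\ell_1$ basis, and put $p=1-\sum_as_as_a^*$.

Left or right multiplication by a generator sends each basis vector to a basis vector or to zero, and each basis vector has at most two preimages. So these multiplications are weak$^*$ continuous with respect to the natural predual $c_0$. In particular $p\mathcal B$ is the range of a weak$^*$ continuous projection. It follows that the right $\mathcal B$-module
\[\mathcal M=\mathcal B\oplus\Big(\sum_{n\ge1}p\mathcal B\Big)_{\ell_1}\]
is the dual of a space $V\cong c_0$. Let $\cS$ consist of the preadjoints of the right multiplications of $\mathcal M$ by the generators. The adjoints of the members of $\cS'$ are precisely the weak$^*$ continuous module endomorphisms of $\mathcal M$. Let $\X$ be the space given by Theorem B.

The map $b\mapsto(s_0^*b,\dots,s_d^*b,pb)$ is a weak$^*$ continuous module isomorphism of $\mathcal B$ onto $\mathcal B^{d+1}\oplus p\mathcal B$. Rearranging the copies of $p\mathcal B$, we obtain such an isomorphism of $\mathcal M$ onto $\mathcal M^{d+1}$. Its preadjoint and the inverse of that are matrices over $\cS'$. Applying $\Phi$ to their entries gives $\X\cong\X^{d+1}$. Therefore $\X^r\cong\X^s$ whenever $r\equiv s\pmod d$.

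For the converse, let $\mathcal O_{d+1}$ be the Cuntz algebra, generated by isometries $S_0,\dots,S_d$ with $\sum S_aS_a^*=1$. The assignment $s_a\mapsto S_a$, $s_a^*\mapsto S_a^*$ defines a bounded unital homomorphism $\pi:\mathcal B\to\mathcal O_{d+1}$ with $\pi(p)=0$.

Write a bounded module endomorphism $T$ of $\mathcal M$ as a $2\times2$ matrix $(T_{ab})$ with respect to the two summands of $\mathcal M$. Put $\chi(T)=\pi(T_{11}1)$. On each copy of $p\mathcal B$ we have $T_{12}(pb)=T_{12}(p)\,pb$, and so $\pi T_{12}=0$. Also $T_{11}b=(T_{11}1)b$. These two facts show that $\chi$ is a unital homomorphism.

Suppose that $\X^r\cong\X^s$. The isomorphism and its inverse are mutually inverse rectangular matrices over $\LL(\X)$. Apply the homomorphism $\LL(\X)\to\cS'$, take adjoints, and apply $\chi$. We get mutually inverse $r\times s$ and $s\times r$ matrices over $\mathcal O_{d+1}$. Hence $r[1]=s[1]$ in $K_0(\mathcal O_{d+1})$. By Cuntz's theorem \cite{C}, this group is cyclic of order $d$ and is generated by $[1]$. Thus $r\equiv s\pmod d$.
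\end{proof}

\begin{Remark}
The space of Theorem A fails the bounded approximation property, so it has no basis. Indeed, by the open mapping theorem each $T\in\G(\X)$ has an extension $c_0\to\X$ of norm at most a fixed multiple of $\|T\|$. Extend in this way a bounded sequence of finite rank operators converging strongly to the identity. A weak$^*$ limit point of the adjoints would factor the identity of $\X^*$ through $\ell_1$, which we have excluded. Nevertheless every compact operator on $\X$ is approximable. Spaces with this last property and without the approximation property were recently obtained in \cite{AC} by Pisier's method.
\end{Remark}

\begin{Remark}
Our proof depends on Sobczyk's theorem and on the second formula in \eqref{identity}, and both are special to $c_0$. We do not know whether the analogue of Theorem A holds for subspaces of $\ell_p$, $1\le p<\infty$, $p\ne2$.
\end{Remark}

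\end{document}
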